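\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{itemsep=1ex,leftmargin=2em,label={\rm(\roman*)}}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ex}{ex}

\title{A logarithmic paucity exponent for Vinogradov's system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

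\begin{abstract}
We prove that Vinogradov's system of degree $k$ with $k+1$ variables on each side has $O(N^{2\log(k+1)+3+\eps})$ non-diagonal solutions in positive integers up to $N$. The exponent obtained by Vaughan and Wooley in 1997 is about $2\sqrt{k}$. We prove similar estimates for systems with a missing equation and for systems of odd powers.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Equal sums of powers and the paucity problem}
Vinogradov's system of degree $k$ consists of the equations
\begin{equation}\label{EqVinogradov}
x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j\,,\qquad 1\le j\le k\,.
\end{equation}
Let $J_{s,k}(N)$ be the number of its solutions in integers $1\le x_i,y_i\le N$. A solution is \emph{diagonal} if $(y_1,\dots,y_s)$ is a permutation of $(x_1,\dots,x_s)$. The number $T_s(N)$ of diagonal solutions is asymptotic to $s!\,N^s$.

By Newton's identities, every solution is diagonal when $s\le k$. In the first remaining case, $s=k+1$, a non-diagonal solution is the same thing as an identity
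\begin{equation}\label{EqIdeal}
\prod_{i=1}^{k+1}(t-x_i)-\prod_{i=1}^{k+1}(t-y_i)=c
\end{equation}
with a non-zero constant $c$. These are the \emph{ideal solutions} of the Prouhet--Tarry--Escott problem, see \cite[Ch.~11]{Bor02}. Examples are known only for small $k$, and each example produces $\gg N^2$ solutions by translation and dilation. The paucity problem asks how many such solutions there can be.

Hua \cite{Hua65} showed that $J_{k+1,k}(N)\ll N^{k+1+\eps}$. This is a case of the main conjecture in Vinogradov's mean value theorem, now proved for all $s$ and $k$ \cite{BDG16}, \cite{Woo19}. Such estimates count the diagonal solutions together with the others. Vaughan and Wooley \cite{VW97} separated the two kinds and proved that
\begin{equation}\label{EqVW}
J_{k+1,k}(N)-T_{k+1}(N)\ll_{k,\eps} N^{\alpha_{k+1}+\eps}\,,\qquad \alpha_n=\min_{1\le m\le n}\Big(m+\frac nm\Big)\,.
\end{equation}
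Here $2\sqrt n\le\alpha_n\le\sqrt{4n+1}$. To our knowledge, the order of growth of this exponent has not been improved since.

Our goal is to show that the exponent need not grow like any power of $k$. In Theorem~\ref{TheoremVinogradov} we prove that
\begin{equation}\label{EqMain}
J_{k+1,k}(N)-T_{k+1}(N)\ll_{k,\eps} N^{2\log(k+1)+3+\eps}\,,
\end{equation}
where $\log$ is the natural logarithm. This is stronger than \eqref{EqVW} for every $k\ge19$. We do not obtain an exponent independent of $k$; that remains open (Question~\ref{QuestionBounded}).

Two relatives of \eqref{EqVinogradov} have been treated by the method of \cite{VW97}. The first has $k$ variables on each side and omits the equation of degree $k-d$. Wooley \cite{Woo23} bounded its non-diagonal solutions with an exponent of order $\sqrt k+d^2$, and showed that the diagonal solutions dominate when $d\le (k-2)/4$. We obtain the exponent $2\log k+2d+3$, so they dominate when $d<k/2-\log k-3/2$. The second is the system of odd powers studied by Br\"udern and Robert \cite{BR12}, for which Wooley \cite{Woo} obtained an exponent of order $\sqrt k$. We replace it by $2\log(2k+2)+4$.

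Like Vaughan and Wooley, we use the multiplicative relations among the differences $x_i-y_j$ that follow from \eqref{EqIdeal}. They fix several variables at once and then appeal to the divisor bound. We fix the prime factors of $c$ one at a time, choosing each of them according to the shape of a lattice. Three ingredients have close precedents. Pairing the factors of two terms of an identity modulo a factor of the third is familiar from the work of Dvir and Shpilka \cite{DS07} on depth-three circuits. Estimating a rank by a trace, as we do in Lemma~\ref{LemmaTrace}, is the mechanism behind the Sylvester--Gallai theorems of \cite{BDWY11} and \cite{DSW14}. Finally, we set aside the primes dividing certain determinants, much as one sets aside primes of bad reduction in the determinant method \cite{HB02}.

\subsection{Outline of the paper}
Put $n=k+1$. Substituting $t=x_i$ and $t=y_j$ in \eqref{EqIdeal}, we see that every row and every column of the matrix $(|x_i-y_j|)$ has product $|c|$. We call a matrix with this property a magic square. In \S\ref{SectionMatrices} we recall that each prime factor $p$ of $c$ then comes with a permutation $\sigma$ such that $x_i\equiv y_{\sigma(i)}\pmod p$ for all $i$. We also introduce a slightly larger class of matrices, called admissible, which covers all three systems.

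The idea of the count is as follows. If some prime factors of $c$ and their permutations are given, then the solution lies in a known lattice. Suppose that this lattice has $N^x$ points of the relevant size. Naming one more prime $p\approx N^w$ multiplies the number of cases by about $N^w$. In \S\ref{SectionLattices} we show that $p$ can be chosen so that $x$ drops to about $(1-w/2)x$. The reason is that the permutations together cover the complete bipartite graph, and so on average they impose many independent conditions on any space of short vectors. Initially $x$ is about $2n$. It falls to $2$ once the product of the named primes reaches about $N^{2\log n}$.

Conditions that are independent over $\R$ may become dependent modulo $p$. The primes for which this happens are determined by the spaces of short vectors, and these spaces change only a bounded number of times. Such primes can therefore be named at a negligible cost. We carry this out in \S\ref{SectionCounting}, and in \S\ref{SectionApplications} we deduce the estimates for the three systems.

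\section{Difference matrices and magic squares}\label{SectionMatrices}
Throughout \S\ref{SectionMatrices}--\ref{SectionCounting} the integer $n\ge2$ is fixed, and all matrices have size $n\times n$. Divisibility and quotients of matrices are understood entry by entry.

\subsection{The space of difference matrices}
Let $\E$ be the real vector space of matrices $z=(x_i-y_j)$ with $x,y\in\R^n$. It has dimension
\[
r=2n-1\,.
\]
Every $z\in\E$ comes from a unique pair $(x,y)$ with $\sum x_i+\sum y_j=0$. Using this pair, we make $\E$ a Euclidean space by putting $\|z\|^2=\sum x_i^2+\sum y_j^2$. For a permutation $\sigma\in\mathfrak S_n$ consider the linear map
\[
\pi_\sigma\colon\E\longrightarrow\R^n\,,\qquad \pi_\sigma(z)=(z_{1\sigma(1)},\dots,z_{n\sigma(n)})\,.
\]

\begin{lemma}\label{LemmaTrace}
Let $f^1,\dots,f^m$ be an orthonormal basis of a subspace $W\subseteq\E$. Then
\begin{enumerate}
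\item $\sum_{i,j}(f^l_{ij})^2\ge n$ for every $l$,
\item $\sum_{l}(f^l_{ij})^2\le2$ for all $i,j$,
\item $\frac12\sum_{l}\sum_i(f^l_{i\sigma(i)})^2\le\dim\pi_\sigma(W)$ for every $\sigma\in\mathfrak S_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\sum y_j=-\sum x_i$, then
\[
\sum_{i,j}(x_i-y_j)^2=n\sum_i x_i^2+n\sum_j y_j^2+2\Big(\sum_i x_i\Big)^2\,,
\]
which gives (i). The functional $z\mapsto z_{ij}$ is the scalar product with the vector of $\R^{2n}$ having $x_i=1$, $y_j=-1$ and all other coordinates zero. This vector has coordinate sum $0$ and length $\sqrt2$, so (ii) is Bessel's inequality. The $n$ vectors belonging to the pairs $(i,\sigma(i))$ are orthogonal, so $\pi_\sigma/\sqrt2$ has operator norm $1$. The left-hand side of (iii) is the sum of the squares of the singular values of the restriction of $\pi_\sigma/\sqrt2$ to $W$. Each of them is at most $1$, and exactly $\dim\pi_\sigma(W)$ of them are non-zero.
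\end{proof}

\subsection{Magic squares}
A \emph{magic square} is a matrix $u$ of positive integers in which all rows and all columns have the same product. We call this product the \emph{constant} of $u$. For a set $S$ of primes, let $u_S$ be the matrix with entries $\prod_{p\in S}p^{\ord_p(u_{ij})}$. Both $u_S$ and $u/u_S$ are magic squares.

\begin{lemma}\label{LemmaKonig}
Let $u$ be a magic square with constant $c$. There is a finite list of pairs $(p_\alpha,\sigma_\alpha)$, where the $p_\alpha$ are primes, not necessarily distinct, and $\sigma_\alpha\in\mathfrak S_n$, such that
\[
c=\prod_\alpha p_\alpha\qquad\text{and}\qquad u_{ij}=\prod_{\alpha\,:\,\sigma_\alpha(i)=j}p_\alpha\,.
\]
\end{lemma}
\begin{proof}
By K\H{o}nig's theorem, a matrix of non-negative integers whose rows and columns all sum to $m$ is a sum of $m$ permutation matrices, see \cite[Ch.~20]{Sch03}. Apply this to $(\ord_p(u_{ij}))$ for each prime $p$ dividing $c$.
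\end{proof}

For the two relatives of Vinogradov's system, the matrix of differences is only divisible by a magic square. The next lemma produces such a divisor.

\begin{lemma}\label{LemmaCongruence}
Let $x,y\in\Z^n$ satisfy $x_i\ne y_j$ for all $i,j$. Assume that the polynomials $P=\prod(t-x_i)$ and $Q=\prod(t-y_j)$ are congruent coefficientwise modulo a positive integer $c$. Then $(x_i-y_j)$ is divisible by a magic square with constant $c$.
\end{lemma}
\begin{proof}
Fix a prime $p$ dividing $c$, and put $m=\ord_p(c)$ and $b_{ij}=\ord_p(x_i-y_j)$. It suffices to find integers $0\le b'_{ij}\le b_{ij}$ with all row and column sums equal to $m$. First we show that
\begin{equation}\label{EqCut}
\sum_{i\in I,\ j\in J}b_{ij}\ge m\,(|I|+|J|-n)\qquad\text{for all } I,J\subseteq\{1,\dots,n\}\,.
\end{equation}
We may assume that $I$ and $J$ are non-empty. Let $P_I=\prod_{i\in I}(t-x_i)$ and $Q_J=\prod_{j\in J}(t-y_j)$. Multiplication by $Q_J$ on $\Z[t]/(P_I)$ has determinant $\prod_{I\times J}(x_i-y_j)$, so the ring $\Z[t]/(P_I,Q_J)$ has order $\prod_{I\times J}|x_i-y_j|$. The ring
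\[
A=(\Z/p^m)[t]/(P)=(\Z/p^m)[t]/(Q)
\]
has order $p^{mn}$, and its ideals $(P_I)$ and $(Q_J)$ have orders $p^{m(n-|I|)}$ and $p^{m(n-|J|)}$. Hence $A/(P_I,Q_J)$ is a $p$-group of order at least $p^{m(|I|+|J|-n)}$. It is a quotient of $\Z[t]/(P_I,Q_J)$, which proves \eqref{EqCut}.

Now form a network with an edge of capacity $m$ from the source to each row, an edge of capacity $b_{ij}$ from row $i$ to column $j$, and an edge of capacity $m$ from each column to the sink. Given a cut, let $I$ be the set of rows on the side of the source and $J$ the set of columns on the side of the sink. Its capacity is
\[
m(n-|I|)+\sum_{I\times J}b_{ij}+m(n-|J|)\ge mn\,.
\]
By the integral max-flow min-cut theorem \cite[Ch.~10]{Sch03} there is an integral flow of value $mn$. We take $b'_{ij}$ to be the flow from row $i$ to column $j$.
\end{proof}

\begin{definition}\label{DefinitionAdmissible}
Let $N\ge2$ and $\tau\ge0$. An integer matrix $a\in\E$ is \emph{$(N,\tau)$-admissible} if $0<|a_{ij}|\le N$ for all $i,j$ and $a$ is divisible by a magic square $u$ with
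\begin{equation}\label{EqDefect}
\prod_{i,j}\frac{|a_{ij}|}{u_{ij}}\le N^{\tau n}\,.
\end{equation}
\end{definition}

For instance, a solution of \eqref{EqIdeal} in $[1,N]$ gives an $(N,0)$-admissible matrix.

\section{Lattices of difference matrices}\label{SectionLattices}
In this section we study how the number of short vectors in a lattice changes when we impose the congruences belonging to one prime. We fix $\tau\ge0$ and $0<\eta<1$, and put
\[
L=\log N\,,\qquad H=\lceil r/\eta\rceil\,,\qquad C=r\log\big(6r(r^2+1)\big)\,.
\]
We assume that $N$ is large enough that $4n\log2\le\eta L$.

\subsection{The excess and the flag}
Let $B$ and $D$ be matrices of positive integers, with $B_{ij}\le2N$. They define a norm on $\E$ and a lattice of rank $r$:
\[
|z|_B=\max_{i,j}\frac{|z_{ij}|}{B_{ij}}\,,\qquad \Lambda_D=\{z\in\E\mid z_{ij}\in D_{ij}\Z\text{ for all }i,j\}\,.
\]
Let $\lambda_1\le\dots\le\lambda_r$ be the successive minima of $\Lambda_D$ for this norm. Note that $\lambda_1\ge1/(2N)$.

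\begin{definition}
The \emph{excess} of the pair $(B,D)$ is
\[
\ex(B,D)=\sum_{l=1}^r\max(0,-\log\lambda_l)\,.
\]
Its \emph{flag} is the sequence of subspaces $W_1\supseteq\dots\supseteq W_H$, where $W_h$ is the real span of the vectors $z\in\Lambda_D$ with $|z|_B\le N^{-h/H}$.
\end{definition}

\begin{lemma}\label{LemmaExcess}
The excess and the flag have the following properties.
\begin{enumerate}
\item We have $0\le\ex(B,D)\le2nL$.
\item If $D$ divides $D'$, then $\ex(B,D')\le\ex(B,D)$, and each member of the flag of $(B,D')$ is contained in the corresponding member of the flag of $(B,D)$.
\item We have $\frac LH\sum_{h=1}^H\dim W_h\ge\ex(B,D)-\eta L-r\log2$.
\item For $T\ge1$ we have
\[
r^{-r}\exp(\ex(B,D))\le\#\{z\in\Lambda_D\mid |z|_B\le T\}\le(6T)^r\exp(\ex(B,D))\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $b_l=\max(0,-\log\lambda_l)$. Then $b_l\le L+\log2$, and (i) follows because $r\log2\le L$. Part (ii) holds because $\Lambda_{D'}\subseteq\Lambda_D$.

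The dimension of $W_h$ is the number of $l$ with $b_l\ge hL/H$. Therefore
\[
\frac LH\sum_{h=1}^H\dim W_h=\frac LH\sum_{l=1}^r\min\big(H,\lfloor b_lH/L\rfloor\big)\ge\sum_{l=1}^r\Big(b_l-\frac LH-\log2\Big)\,,
\]
and (iii) follows from $r/H\le\eta$.

For the lower bound in (iv), take linearly independent $v_l\in\Lambda_D$ with $|v_l|_B=\lambda_l$ and count the sums $\sum m_lv_l$ with integers $0\le m_l\le1/(r\lambda_l)$. For the upper bound, a theorem of Henk \cite{Hen02} states that in a lattice of rank $r$ with successive minima $\lambda_l$ the number of points of norm at most $T$ is at most $2^{r-1}\prod_l\lfloor2T/\lambda_l+1\rfloor$. Each factor is at most $3T\exp(b_l)$.
\end{proof}

\subsection{Exceptional primes}
Let $W_1\supseteq\dots\supseteq W_H$ be the flag of $(B,D)$.

\begin{definition}\label{DefinitionExceptional}
A prime $p$ is \emph{exceptional} for $(B,D)$ if $\log p\le2C/\eta$, or if for some $h$ and $\sigma$ the image of $\pi_\sigma(W_h\cap\Z^{n\times n})$ in $\F_p^n$ has dimension less than $\dim\pi_\sigma(W_h)$.
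\end{definition}

The set of exceptional primes depends on $(B,D)$ only through the flag.

\begin{lemma}\label{LemmaExceptional}
The product of the exceptional primes is at most $N^K$, where $K$ depends only on $n$ and $\eta$.
\end{lemma}
\begin{proof}
Fix $h$ and $\sigma$ with $\kappa=\dim\pi_\sigma(W_h)>0$. The space $W_h$ is spanned by integer matrices with entries at most $2N$ in absolute value. Choose $\kappa$ of them whose images under $\pi_\sigma$ are linearly independent. These images have a non-zero $\kappa\times\kappa$ minor, of absolute value at most $n!\,(2N)^n$. Every prime that is exceptional because of $(h,\sigma)$ divides this minor. There are $H\cdot n!$ pairs $(h,\sigma)$, and the primes with $\log p\le2C/\eta$ have bounded product.
\end{proof}

\subsection{Adding a prime}
For a prime $p$ and a permutation $\sigma$, put
\begin{equation}\label{EqGain}
G(p,\sigma)=\sum_{h=1}^H\kappa_h(\mu_h-\mu_{h-1})\,,\quad\text{where}\quad\kappa_h=\dim\pi_\sigma(W_h)\,,\quad\mu_h=\min(\log p,\,hL/H)\,.
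\end{equation}
This quantity measures the effect of the congruences $z_{i\sigma(i)}\equiv0\pmod p$.

\begin{lemma}\label{LemmaGain}
Let $p$ be a prime which is not exceptional for $(B,D)$ and divides no entry of $D$. Let $D'$ be a multiple of $D$ such that $p$ divides $D'_{i\sigma(i)}$ for all $i$. Then
\[
\ex(B,D')\le\ex(B,D)-G(p,\sigma)+C\,.
\]
\end{lemma}
\begin{proof}
Let $\varphi\colon\Lambda_D\to\F_p^n$ be the reduction of $\pi_\sigma$ modulo $p$. It vanishes on $\Lambda_{D'}$. Multiplication by $\prod D_{ij}$, which is prime to $p$, maps $W_h\cap\Z^{n\times n}$ into $W_h\cap\Lambda_D$. Since $p$ is not exceptional, it follows that $\varphi(W_h\cap\Lambda_D)$ has dimension at least $\kappa_h$.

The group $W_h\cap\Lambda_D$ is generated by vectors of norm at most $rN^{-h/H}$. Indeed, $W_h$ has a basis of lattice vectors of norm at most $N^{-h/H}$, and the group is generated by this basis together with the lattice points of the parallelepiped which it spans.

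Put $\kappa_{H+1}=0$. For $h=H,H-1,\dots,1$ in turn, we can therefore choose $\kappa_h-\kappa_{h+1}$ vectors in $W_h\cap\Lambda_D$ of norm at most $rN^{-h/H}$, in such a way that the images under $\varphi$ of all the chosen vectors are linearly independent. Write $h(v)$ for the stage at which $v$ was chosen, and consider the sums
\[
\sum_vm_vv\,,\qquad m_v\in\Z\,,\quad0\le m_v<\exp(\mu_{h(v)})\,.
\]
Since $m_v<p$, they have distinct images under $\varphi$, so they lie in distinct cosets of $\Lambda_{D'}$. Since $m_v<N^{h(v)/H}$, they have norm at most $r^2$. Their number is at least
\[
\exp\Big(\sum_{h=1}^H(\kappa_h-\kappa_{h+1})\mu_h\Big)=\exp(G(p,\sigma))\,.
\]
Adding these sums to the points of $\Lambda_{D'}$ of norm at most $1$, we obtain distinct points of $\Lambda_D$ of norm at most $r^2+1$. By Lemma~\ref{LemmaExcess}(iv),
\[
r^{-r}\exp(\ex(B,D'))\exp(G(p,\sigma))\le\big(6(r^2+1)\big)^r\exp(\ex(B,D))\,.\qedhere
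\]
\end{proof}

\subsection{The choice of a prime}\label{SectionChoice}
Let $a$ be an $(N,\tau)$-admissible matrix. Fix a magic square $u$ as in Definition~\ref{DefinitionAdmissible}, and let $c$ be its constant. Let $B_{ij}$ be the power of $2$ with $|a_{ij}|\le B_{ij}<2|a_{ij}|$. For every set $S$ of primes we have
\begin{equation}\label{EqMembership}
a\in\Lambda_{u_S}\qquad\text{and}\qquad|a|_B\le1\,.
\end{equation}
We normalize the excess by putting
\[
\xi(S)=\frac{\ex(B,u_S)}{L}-2\tau-3\eta\,.
\]

\begin{proposition}\label{PropositionChoice}
Assume that $\xi(S)>0$ and that no prime divisor of $c$ outside $S$ is exceptional for $(B,u_S)$. Then $c$ has a prime divisor $p\notin S$ such that
\[
\xi(S\cup\{p\})\le\Big(1-\frac{\log p}{2L}\Big)\xi(S)\,.
\]
\end{proposition}
\begin{proof}
Put $D=u_S$ and $u'=u/D$, and let $(p_\alpha,\sigma_\alpha)$ be the list which Lemma~\ref{LemmaKonig} attaches to $u'$. The entries of $u'$ are at most $N$, so
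\begin{equation}\label{EqTotalCost}
\sum_\alpha\log p_\alpha\le nL\,.
\end{equation}
We will compare this with the sum of the numbers $G(p_\alpha,\sigma_\alpha)$ defined by the flag of $(B,D)$.

Choose an orthonormal basis $(f^l)$ of $W_1$ which contains a basis of each $W_h$. Let $h(l)$ be the largest $h$ with $f^l\in W_h$, and put $s_l=h(l)L/H$. By Lemma~\ref{LemmaExcess}(iii),
\begin{equation}\label{EqLevels}
\sum_ls_l=\frac LH\sum_{h=1}^H\dim W_h\ge\ex(B,D)-\eta L-r\log2\,.
\end{equation}
The differences $\mu_h-\mu_{h-1}$ in \eqref{EqGain} are non-negative. Applying Lemma~\ref{LemmaTrace}(iii) to each $W_h$, we get
\[
G(p,\sigma)\ge\frac12\sum_l\sum_i(f^l_{i\sigma(i)})^2\min(\log p,s_l)\,.
\]
We sum this over the list. Since $\log u'_{ij}=\sum_{\sigma_\alpha(i)=j}\log p_\alpha$ and the function $\min(\,\cdot\,,s_l)$ is subadditive on $[0,\infty)$,
\begin{equation}\label{EqSumGain}
\sum_\alpha G(p_\alpha,\sigma_\alpha)\ge\frac12\sum_l\sum_{i,j}(f^l_{ij})^2\min(\log u'_{ij},s_l)\,.
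\end{equation}

Next, put $\delta_{ij}=\log(B_{ij}/u_{ij})\ge0$. By \eqref{EqDefect},
\begin{equation}\label{EqSumDefect}
\sum_{i,j}\delta_{ij}\le\tau nL+n^2\log2\,.
\end{equation}
Suppose that $f^l_{ij}\ne0$. By the definition of $W_{h(l)}$ there is a vector $z\in\Lambda_D$ with $|z|_B\le\exp(-s_l)$ and $z_{ij}\ne0$. Then $D_{ij}\le|z_{ij}|\le B_{ij}\exp(-s_l)$, which means that $s_l\le\log u'_{ij}+\delta_{ij}$. So in every non-zero term of \eqref{EqSumGain} the minimum is at least $s_l-\delta_{ij}$. Using parts (i) and (ii) of Lemma~\ref{LemmaTrace}, and then \eqref{EqLevels} and \eqref{EqSumDefect}, we obtain
\begin{align*}
\sum_\alpha G(p_\alpha,\sigma_\alpha)&\ge\frac n2\sum_ls_l-\sum_{i,j}\delta_{ij}\\
&\ge\frac n2\Big(\ex(B,D)-2\tau L-\eta L-(r+2n)\log2\Big)\ge\frac{nL}2\big(\xi(S)+\eta\big)\,.
\end{align*}
The last step uses $(r+2n)\log2\le\eta L$.

The right-hand side is positive, so the list is not empty. By \eqref{EqTotalCost} it contains a pair $(p,\sigma)$ with
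\[
G(p,\sigma)\ge\frac{\log p}2\big(\xi(S)+\eta\big)\,.
\]
The prime $p$ divides $c$ and lies outside $S$. It is not exceptional, so $\frac12\eta\log p\ge C$. Lemma~\ref{LemmaGain} applies with $D'=u_{S\cup\{p\}}$ and gives $\ex(B,D')\le\ex(B,D)-\frac12\xi(S)\log p$. Dividing by $L$, we get the claim.
\end{proof}

\section{Counting admissible matrices}\label{SectionCounting}
We now iterate Proposition~\ref{PropositionChoice} and count the possible outcomes.

\subsection{Chains of lattices}
We keep the notation of \S\ref{SectionChoice} and put
\[
A=2\log n+2\tau+2+3\eta\,.
\]

\begin{proposition}\label{PropositionChain}
For every $(N,\tau)$-admissible matrix $a$ there exist a positive integer $q$ and matrices $D^0,\dots,D^m$ of positive integers not exceeding $N$, with $m\le rH+1$, such that the following hold.
\begin{enumerate}
\item All entries of $D^0$ are equal to $1$, and $D^\nu$ divides $D^{\nu+1}$ for $0\le\nu<m$.
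\item Every prime dividing an entry of $D^{\nu+1}/D^\nu$ either divides $q$ or is exceptional for $(B,D^\nu)$.
\item The matrix $a$ lies in $\Lambda_{D^m}$, and $q\exp(\ex(B,D^m))\le N^A$.
\end{enumerate}
\end{proposition}
\begin{proof}
Start with $S=\varnothing$ and $q=1$. As long as $\xi(S)>2$, enlarge $S$ by one prime according to the following rule. If some prime divisor of $c$ outside $S$ is exceptional for $(B,u_S)$, add it to $S$ and leave $q$ unchanged. Otherwise add the prime $p$ given by Proposition~\ref{PropositionChoice} and replace $q$ by $pq$. Each step adds a new prime divisor of $c$, so the process stops, and at the end $\xi(S)\le2$.

Consider the increasing concave function
\[
F(\xi)=\begin{cases}\xi&\text{for }\xi\le2\,,\\ 2+2\log(\xi/2)&\text{for }\xi\ge2\,.\end{cases}
\]
We claim that $F(\xi(S))+(\log q)/L$ never increases. For a step of the first kind this follows from Lemma~\ref{LemmaExcess}(ii). For a step of the second kind put $\xi=\xi(S)$ and $w=(\log p)/L$. Since $F'(\xi)=2/\xi$,
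\[
F(\xi(S\cup\{p\}))\le F\Big(\xi-\frac{w\xi}2\Big)\le F(\xi)-w\,,
\]
as required. Initially $\xi(S)\le2n$ by Lemma~\ref{LemmaExcess}(i). So at the end
\[
\xi(S)+\frac{\log q}L\le F(2n)=2\log n+2\,,
\]
that is, $q\exp(\ex(B,u_S))\le N^A$.

By Lemma~\ref{LemmaExcess}(ii), the sum $\sum_h\dim W_h$ strictly decreases whenever the flag of $(B,u_S)$ changes. Hence the flag changes at most $rH$ times. Let $D^0$ be the initial value of $u_S$, let $D^1,\dots,D^{m-1}$ be its values immediately after these changes, and let $D^m$ be its final value. Every step between $D^\nu$ and $D^{\nu+1}$ starts from a pair with the same flag as $(B,D^\nu)$, and therefore with the same exceptional primes. This gives (ii). Part (i) holds by construction, and the remaining assertion of (iii) is \eqref{EqMembership}.
\end{proof}

\subsection{The main estimate}
We need the following standard bound.

\begin{lemma}\label{LemmaSmooth}
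Let $M$ be a positive integer and $\theta>0$. The number of positive integers up to $N$ all of whose prime factors divide $M$ is $\ll_\theta(MN)^\theta$.
\end{lemma}
\begin{proof}
Giving each such integer $d$ the weight $(N/d)^\theta\ge1$, we see that their number is at most $N^\theta\prod_{p\mid M}(1-p^{-\theta})^{-1}$. For all but finitely many primes, $(1-p^{-\theta})^{-1}\le p^\theta$.
\end{proof}

\begin{theorem}\label{TheoremAdmissible}
Let $n\ge2$, $\tau\ge0$ and $\eps>0$. The number of $(N,\tau)$-admissible matrices of size $n$ is
\[
\ll_{n,\tau,\eps}N^{2\log n+2\tau+2+\eps}\,.
\]
\end{theorem}
\begin{proof}
Fix $0<\eta<1$. Implied constants below depend on $n$, $\tau$ and $\eta$, and we may assume that $N$ is large. To each admissible matrix $a$ we attach the matrix $B$ from \S\ref{SectionChoice} and the data $q,D^0,\dots,D^m$ from Proposition~\ref{PropositionChain}. The entries of $B$ are powers of $2$ not exceeding $2N$, so there are $\ll N^\eta$ possibilities for $B$. The excess is non-negative, so $q\le N^A$.

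Fix $B$ and $q$, and suppose that $D^\nu$ is known. By Lemma~\ref{LemmaExceptional}, the product $M$ of $q$ and the exceptional primes for $(B,D^\nu)$ is at most $N^{A+K}$. Each entry of $D^{\nu+1}/D^\nu$ is at most $N$, and its prime factors divide $M$. By Lemma~\ref{LemmaSmooth}, there are $\ll_\theta N^{(A+K+1)\theta}$ possibilities for this entry. The whole sequence is determined by $m$ and by at most $n^2(rH+1)$ such entries. Taking $\theta$ small enough in terms of $n$, $\tau$ and $\eta$, we find that there are $\ll N^\eta$ possible sequences $D^0,\dots,D^m$.

Once all these data are fixed, $a$ is a point of $\Lambda_{D^m}$ with $|a|_B\le1$. By Lemma~\ref{LemmaExcess}(iv) and Proposition~\ref{PropositionChain}(iii), there are $\ll N^A/q$ such points. The number of admissible matrices is therefore
\[
\ll N^{2\eta}\sum_{q\le N^A}\frac{N^A}q\ll N^{A+3\eta}=N^{2\log n+2\tau+2+6\eta}\,.
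\]
It remains to take $\eta\le\eps/6$.
\end{proof}

\begin{remark}
The coefficient of $\tau$ cannot be replaced by a smaller absolute constant. Indeed, let $0<\tau\le n$ and take $u_{ij}=1$. Every integer matrix in $\E$ with non-zero entries of absolute value at most $N^{\tau/n}$ is admissible, and there are $\gg N^{(2-1/n)\tau}$ of them.
\end{remark}

\begin{corollary}\label{CorollaryPolynomials}
Let $n\ge2$, $\tau\ge0$ and $\Gamma\ge1$. Consider the pairs $x,y\in\Z^n$ with $|x_i|,|y_j|\le N$ and $x_i\ne y_j$ for all $i,j$, for which
\[
\prod_{i=1}^n(t-x_i)-\prod_{j=1}^n(t-y_j)=c\,R(t)
\]
for some $c\in\Z$ and some $R\in\Z[t]$ satisfying $|R(y_j)|\le\Gamma N^\tau$ for all $j$. These pairs give rise to $\ll_{n,\tau,\Gamma,\eps}N^{2\log n+2\tau+2+\eps}$ different matrices $(x_i-y_j)$.
\end{corollary}
\begin{proof}
Substituting $t=y_j$, we get $\prod_i|x_i-y_j|=|c\,R(y_j)|$. In particular $c\ne0$. By Lemma~\ref{LemmaCongruence}, the matrix $(x_i-y_j)$ is divisible by a magic square $u$ with constant $|c|$, and
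\[
\prod_{i,j}\frac{|x_i-y_j|}{u_{ij}}=\prod_j|R(y_j)|\le(\Gamma N^\tau)^n\,.
\]
For large $N$ the matrix is thus $(2N,\tau+\eps/4)$-admissible, and we apply Theorem~\ref{TheoremAdmissible} with $\eps/2$ in place of $\eps$.
\end{proof}

\section{Systems of equal sums of powers}\label{SectionApplications}
In this section we apply Corollary~\ref{CorollaryPolynomials} to the three systems from the introduction. We write $P=\prod(t-x_i)$ and $Q=\prod(t-y_j)$. In each case the starting point is the identity of formal power series in $1/t$
\begin{equation}\label{EqNewton}
\frac PQ=\exp\Big(-\sum_{j\ge1}\frac1{jt^j}\sum_i(x_i^j-y_i^j)\Big)\,.
\end{equation}

\subsection{Vinogradov's system}
We first prove \eqref{EqMain}.

\begin{theorem}\label{TheoremVinogradov}
For every $k\ge1$ and $\eps>0$ we have
\[
J_{k+1,k}(N)-T_{k+1}(N)\ll_{k,\eps}N^{2\log(k+1)+3+\eps}\,.
\]
\end{theorem}
\begin{proof}
For a solution of \eqref{EqVinogradov} with $s=k+1$, formula \eqref{EqNewton} gives $P/Q=1+O(t^{-k-1})$, so $P-Q$ is a constant. If the solution is not diagonal, this constant is non-zero, and so $P$ and $Q$ have no common root. Apply Corollary~\ref{CorollaryPolynomials} with $n=k+1$, $R=1$ and $\tau=0$. A solution is determined by its difference matrix and by $x_1$, which takes at most $N$ values.
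\end{proof}

The logarithm arises because each step of Proposition~\ref{PropositionChain} is only guaranteed to remove a proportion of the excess, which may start near $2nL$. Our argument does not decide the following.

\begin{question}\label{QuestionBounded}
Is there an absolute constant $\alpha$ such that $J_{k+1,k}(N)-T_{k+1}(N)\ll_kN^\alpha$ for all $k$?
\end{question}

\subsection{Systems with a missing equation}
Let $I_{k,d}(N)$ be the number of solutions in integers $1\le x_i,y_i\le N$ of
\[
x_1^j+\dots+x_k^j=y_1^j+\dots+y_k^j\,,\qquad1\le j\le k\,,\quad j\ne k-d\,.
\]

\begin{theorem}\label{TheoremIncomplete}
For $k\ge2$, $0\le d<k/2$ and $\eps>0$ we have
\[
I_{k,d}(N)-T_k(N)\ll_{k,\eps}N^{2\log k+2d+3+\eps}\,.
\]
In particular, $I_{k,d}(N)\sim k!\,N^k$ whenever $d<k/2-\log k-3/2$.
\end{theorem}
\begin{proof}
Put $m=k-d$ and $c=-\frac1m\sum_i(x_i^m-y_i^m)$. Since $2m>k$, formula \eqref{EqNewton} becomes
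\begin{equation}\label{EqIncomplete}
\frac PQ=1+ct^{-m}+O(t^{-k-1})\,.
\end{equation}
Multiplying by $Q$, we get $P-Q=cR$, where $R$ is the polynomial part of $Q/t^m$. The polynomial $R\in\Z[t]$ is monic of degree $d$, so $c$ is an integer, and $c\ne0$ if the solution is not diagonal. The coefficient of $t^{d-l}$ in $R$ is $\ll_kN^l$, so $|R(y_j)|\ll_kN^d$.

Suppose that a non-diagonal solution has $x_i=y_j$. Put $P_1=P/(t-x_i)$ and $Q_1=Q/(t-y_j)$. Multiplying \eqref{EqIncomplete} by $Q_1$ gives
\[
P_1-Q_1=ct^{-m}Q_1+O(t^{-2})\,.
\]
Comparing the coefficients of $t^{-1}$, we see that the coefficient of $t^{m-1}$ in $Q_1$ vanishes. This is impossible, because $Q_1$ has degree $k-1\ge m-1$ and all its roots are positive. So Corollary~\ref{CorollaryPolynomials} applies with $n=k$ and $\tau=d$. As before, each difference matrix comes from at most $N$ solutions.
\end{proof}

\subsection{Sums of odd powers}
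Finally, consider the system
\begin{equation}\label{EqOdd}
x_1^{2j-1}+\dots+x_{2k+2}^{2j-1}=0\,,\qquad1\le j\le k\,.
\end{equation}
A solution is \emph{trivial} if its coordinates can be split into pairs with sum zero.

\begin{theorem}\label{TheoremOdd}
For $k\ge1$ and $\eps>0$, the number of non-trivial solutions of \eqref{EqOdd} in integers $|x_i|\le N$ is $\ll_{k,\eps}N^{2\log(2k+2)+4+\eps}$.
\end{theorem}
\begin{proof}
Put $y=-x$, so that $Q(t)=P(-t)$. The power sums of $x$ and $y$ agree in degrees $1,\dots,2k$. By \eqref{EqNewton}, the odd polynomial $P-Q$ has degree at most $1$, so $P-Q=ct$. If $c=0$, then $P$ is even and the solution is trivial. For a non-trivial solution, then, the only possible common root of $P$ and $Q$ is $0$.

If no $x_i$ vanishes, apply Corollary~\ref{CorollaryPolynomials} with $n=2k+2$, $R=t$ and $\tau=1$. If $x_i=0$ for some $i$, remove $x_i$ and $y_i$. The remaining coordinates are the roots of $P/t$ and $Q/t$, which differ by the non-zero constant $c$, and the corollary applies with $n=2k+1$ and $\tau=0$. In both cases the difference matrix has diagonal entries $2x_l$. So it determines the solution, up to the position of the removed coordinate.
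\end{proof}

\end{document}
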